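\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\one}{\mathbf 1}
\newcommand{\od}{\mathrm{od}}

\title[Ricci shrinkers with arbitrarily many ends]{Ricci shrinkers with arbitrarily many ends and prescribed topology at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
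\begin{abstract}
We construct complete gradient shrinking Ricci solitons with any prescribed finite number of ends. More generally, for every finite simplicial complex $X$ and all sufficiently large $n$, we construct a simply connected, asymptotically conical shrinker of dimension $n$ whose link has the homotopy type of $X$ up to a degree proportional to $n$. The solitons are perturbations of circle quotients of intersections of Hermitian quadrics, with $1/n$ as the small parameter. Each of them models a Type I singularity of the Ricci flow on a closed manifold.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
The ends of a shrinking Ricci soliton describe how a singular region of a Ricci flow is attached to the rest of the manifold. One therefore wants to know how many ends a shrinker can have, and what their topology can be. In this paper, we show that once the dimension is allowed to be large, the soliton equation restricts neither the number of ends nor their homotopy type in any fixed range of degrees.

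A gradient shrinking Ricci soliton, or shrinker, is a connected, complete Riemannian manifold $(M^n,g)$ with a smooth function $f$ such that
\[
\Ric+\nabla^2f=\frac12g.
\]
We write $R$ for its scalar curvature. The shrinker is asymptotically conical if, outside a compact set, it is smoothly asymptotic to a cone $dr^2+r^2g_Y$ over a closed manifold $Y$. We call $Y$ the link. Its components correspond to the ends of $M$.

Many results limit the number of ends. Munteanu and Wang proved that a noncompact shrinker has one end if it is K\"ahler \cite{MWkahler}, or if $n\ge4$ and $R\le n/3$ \cite{MWends}. Qu and Wu \cite{QW} and He \cite{He} gave criteria involving the Ricci and Einstein tensors. Munteanu, Schulze and Wang \cite{MSW} and Bertellotti and Buzano \cite{BB} bounded the number of ends under additional hypotheses. Recently, Ou and Wu \cite{OW} proved that a noncompact shrinker with $R\ge(n-1)/2$, or with $|\Ric|^2\le(n-1)/4$, either has one end or is an Einstein cylinder. They also derived restrictions on the scalar curvature of a shrinker with more than two ends.

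Behind these results lies the question whether a shrinker with more than one end must split off a line, as a steady soliton must \cite{MWsteady}; see the introduction of \cite{BB}. The asymptotically conical examples of Feldman, Ilmanen and Knopf \cite{FIK}, Dancer and Wang \cite{DW}, and Angenent and Knopf \cite{AK} all have one end. Our first result answers this question negatively and shows that every finite number of ends occurs.

\begin{theorem}\label{thm:ends}
Let $k\ge1$ be an integer. For every sufficiently large $n$, there is a complete, simply connected, asymptotically conical gradient shrinking Ricci soliton $(M^n,g,f)$ with exactly $k$ ends.
\end{theorem}

This is the case of $k$ points in the following theorem, which prescribes the topology of all the ends at once. A map is called $r$-connected if it induces a bijection on components and, at every base point, isomorphisms on $\pi_i$ for $i<r$ and a surjection on $\pi_r$.

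\begin{theorem}\label{thm:main}
Let $X$ be a nonempty finite simplicial complex, not necessarily connected. There is a constant $c>0$ such that, for every sufficiently large $n$, there is a complete, simply connected, asymptotically conical gradient shrinking Ricci soliton $(M^n,g,f)$ whose link $Y$ admits a $\lfloor cn\rfloor$-connected map
\[
Y\longrightarrow X.
\]
\end{theorem}

Thus the fundamental groups, and the cohomology rings in any fixed range of degrees, can be those of arbitrary connected finite complexes, chosen independently for the different ends.

Stolarski \cite[Theorem 1.1]{St} proved that every complete asymptotically conical shrinker, with connected or disconnected link, is the blow-up limit of a Type I singularity of a closed Ricci flow. We obtain the following consequence.

\begin{corollary}\label{cor:flow}
For every $k\ge1$ and all sufficiently large $n$, some Ricci flow on a closed $n$-manifold develops a Type I singularity modeled on a shrinker with exactly $k$ conical ends.
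\end{corollary}

The dimension required in these statements depends on $k$ or $X$, and we do not estimate it. In particular, we do not decide the splitting question in dimension four, or whether the number of ends is bounded in each fixed dimension.

Theorem~\ref{thm:main} rests on a general existence theorem with purely algebraic hypotheses. Let $B=(B_0,\dots,B_\ell)$ be a system of Hermitian $m\times m$ matrices. We write $B_j(z)=z^*B_jz$ and
\[
\Omega(B)=\{[z]\in\CP^{m-1}:B_j(z)\ge0\text{ for all }j\}.
\]
We call $B$ \emph{transverse} if, at each nonzero $(t,z)\in\R\times\C^m$ where all the forms $t^2+B_j(z)$ are nonnegative, those that vanish have linearly independent differentials. Given positive integers $w_j$ and positive numbers $\mu_j$ with $w_0=\mu_0=1$, put
\[
\varkappa=\sum_{k=0}^\ell\mu_kw_k^2,\qquad H=I+\sum_{k=0}^\ell\mu_kw_k^2B_k.
\]
Writing $\{A,A'\}=AA'+A'A$, define, for a skew-Hermitian matrix $\Xi$,
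\begin{equation}\label{eq:F}
F_j(B,\Xi)=B_j^2+\frac14\sum_{k=0}^\ell\mu_k\{B_k,\{B_k,B_j\}\}
+\frac{w_j^2-1}{\varkappa}B_j-\frac{w_j^2}{\varkappa^2}H+[\Xi,B_j].
\end{equation}
Each $F_j$ is Hermitian. We call $B$ \emph{balanced} if, for some such $w$, $\mu$ and $\Xi$, the map $F=(F_0,\dots,F_\ell)$ vanishes at $(B,\Xi)$ and has surjective differential there.

\begin{theorem}\label{thm:existence}
Let $B=(B_0,\dots,B_\ell)$ be transverse and balanced, with $B_0>0$ and $\Omega(B)\ne\emptyset$. There is a constant $c>0$ such that, for every sufficiently large $n\equiv\ell\pmod2$, there is a complete, simply connected, asymptotically conical gradient shrinking Ricci soliton of dimension $n$ whose link admits a $\lfloor cn\rfloor$-connected map to $\Omega(B)$.
\end{theorem}

To prove Theorem~\ref{thm:existence}, we start with the intersection of quadrics
\[
|y_j|^2=\tau_j+\mu_jB_j(z),\qquad z\in\C^m,\quad y_j\in\R^{p_j+1},\quad \tau_j\approx2p_j,
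\]
and divide by a circle action with weights $w_j$. When the $p_j$ are large, the Gauss and O'Neill formulas show that the quotient is almost a shrinker. We correct it using estimates in Hilbert--Schmidt norms, whose constants do not depend on the dimension. A finite-dimensional obstruction remains, and its leading term is \eqref{eq:F}.

To deduce Theorem~\ref{thm:main}, we take $\mu_1,\dots,\mu_\ell$ small. Then $F=0$ has solutions for which each $B_j$, $j\ge1$, removes approximately a ball from $\CP^{m-1}$, and the centers are in equilibrium for an explicit pair interaction. We find enough equilibria to cut out any finite homotopy type.

Several ingredients come from earlier work. Solving modulo a substitute kernel and then balancing parameters is the scheme of Kapouleas \cite{Ka}. Quadratic Jacobi fields on cylinders and their obstructions are central to the rigidity theory of Colding and Minicozzi \cite{CM}; see also \cite{FL}. The inverse dimension is a familiar expansion parameter in general relativity; see, for example, \cite{ES}. Our Schauder estimate follows the interpolation method of Lunardi \cite{Lu}, and the topological richness of intersections of quadrics is known from \cite{BM}.

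Section~\ref{sec:prelim} collects the results and formulas we need. Section~\ref{sec:algebra} constructs balanced systems with prescribed topology. Section~\ref{sec:approx} defines the approximate solitons and computes their error, and Section~\ref{sec:linear} inverts the linearized operator uniformly in the dimension. The main theorems are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}
Tensor norms are Hilbert--Schmidt norms unless the operator norm is specified. We identify two-tensors with endomorphisms. The symbols $\langle\cdot,\cdot\rangle$ and $\tr$ denote the real inner product and the real trace.

\subsection{Gradient structure and conical ends}
Our construction first gives a soliton whose vector field need not be a gradient. We then apply theorems of Naber \cite[Theorem 1.2]{Na} and of Munteanu and Wang \cite[Theorem 1.1]{MWcone}.

\begin{theorem}\label{thm:Naber}
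Let $(M,g)$ be complete with bounded curvature. If $\Ric+\frac12\mathcal L_Vg=\frac12g$ for a complete vector field $V$, then $\Ric+\nabla^2f=\frac12g$ for some smooth function $f$.
\end{theorem}

\begin{theorem}\label{thm:MW}
A complete noncompact gradient shrinking Ricci soliton whose Ricci curvature tends to zero at infinity is asymptotically conical.
\end{theorem}

\subsection{Formulas that do not depend on the dimension}
We write $S*T$ for a universal linear combination of contractions of $S\otimes T$ in which \emph{no two indices of the same factor are contracted}, and likewise for more factors. By Cauchy--Schwarz, $|S*T|\le C|S||T|$ with $C$ independent of the dimension.

For any Riemannian manifold $(M,g)$ and function $f$, put
\[
E=\Ric+\nabla^2f-\tfrac12g,\qquad\Delta_f=\Delta-\nabla_{\nabla f},\qquad Lh=\Delta_fh+2\Rm(h),
\]
where $\Rm(h)_{ij}=R_{ikjl}h_{kl}$ and $\Rm(g)=\Ric$. The first formula expands the soliton equation in the DeTurck gauge \cite{De}.

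\begin{lemma}\label{lem:deturck}
Let $\tilde g=g+h$ with $|h|<1$, let $\mathcal W^k=\tilde g^{ij}(\tilde\Gamma^k_{ij}-\Gamma^k_{ij})$, and let $V$ be a vector field. Then
\begin{equation}\label{eq:deturck}
\Ric(\tilde g)+\tfrac12\mathcal L_{\nabla f+V-\mathcal W}\,\tilde g-\tfrac12\tilde g
=E+\tfrac12\mathcal L_Vg-\tfrac12Lh+\mathcal N(h),
\end{equation}
where $\mathcal N(h)=\frac12\{E,h\}+\frac12\mathcal L_Vh+\mathcal Q(h)$. Here $\mathcal Q(h)$ is a finite sum of terms
\[
h*\nabla^2h,\qquad\nabla h*\nabla h,\qquad\Rm*h*h,
\]
possibly with further factors $h$ or $\tilde g^{-1}-g^{-1}$.
\end{lemma}
\begin{proof}
Shi's formula \cite[Lemma 2.1]{Shi} has the form
\[
\Ric(\tilde g)-\tfrac12\mathcal L_{\mathcal W}\tilde g
=-\tfrac12\tilde g^{ab}\nabla_a\nabla_bh+\tfrac12\{\tilde g,\Rm(\tilde g^{-1})\}
+\tilde g^{-1}*\tilde g^{-1}*\nabla h*\nabla h,
\]
and in its last term each $\tilde g^{-1}$ joins an index of one factor $\nabla h$ to an index of the other. Add
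$\frac12\mathcal L_{\nabla f}\tilde g=\nabla^2f+\frac12\nabla_{\nabla f}h+\frac12\{\nabla^2f,h\}$
and $\frac12\mathcal L_V\tilde g-\frac12\tilde g$, and use $\tilde g^{-1}=I-h+h^2\tilde g^{-1}$.
\end{proof}

The second formula will be used to estimate derivatives.

\begin{lemma}\label{lem:commute}
For a symmetric two-tensor $h$ and $j\ge0$,
\begin{equation}\label{eq:commute}
\nabla^jLh=\Big(\Delta_f-\frac j2\Big)\nabla^jh
+\sum_{i=0}^j\big(\nabla^{j-i}\Rm*\nabla^ih+\nabla^{j-i}E*\nabla^ih\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $R_{ia}=[\nabla_i,\nabla_a]$. For any tensor $T$,
\[
\nabla_i\Delta_fT=\Delta_f\nabla_iT-(\Ric+\nabla^2f)_{ia}\nabla_aT+2R_{ia}\nabla_aT+(\nabla_aR_{ia}-f_aR_{ia})T,
\]
where $R_{ia}$ acts on the indices of $T$. By the contracted Bianchi identity and the Ricci identity for $\nabla f$, the last coefficient is a skew-symmetrization of $\nabla E$. The lemma follows by induction.
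\end{proof}

\subsection{Transverse systems}
Suppose that $t^2+B_j(z)=0$ for $j$ in some set of indices, and that $\sum c_jB_jz=0$ with real coefficients $c_j$ indexed by this set. Pairing with $z$ gives $t^2\sum c_j=0$. Hence transversality is equivalent to the real linear independence of the vectors $B_jz$ belonging to the vanishing forms. It is unchanged by a complex linear change of $z$, and by multiplying all $B_j$ by one positive constant.

\begin{lemma}\label{lem:stable}
Transverse systems form an open set. On this set, $\Omega(B)$ is a compact manifold with corners whose diffeomorphism type is locally constant.
\end{lemma}
Indeed, openness follows from compactness of the unit sphere. The remaining assertions follow from transversality at $t=0$ and Ehresmann's theorem for manifolds with corners.

\section{Balanced systems with prescribed topology}\label{sec:algebra}
This section is finite-dimensional. Its goal is the following proposition.

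\begin{proposition}\label{prop:algebra}
Let $X$ be a nonempty finite simplicial complex. There are transverse and balanced systems $B=(B_0,\dots,B_\ell)$, with $\ell$ of either parity, such that $B_0>0$ and $\Omega(B)$ is homotopy equivalent to $X$.
\end{proposition}

For an integer $w\ge2$ and a unit vector $v\in\C^m$, put
\[
\delta_w=w\sqrt{w^2+8},\qquad\beta_w=\tfrac12(\delta_w-w^2),\qquad B_{v,w}=\beta_wI-\delta_wvv^*.
\]
Then
\begin{equation}\label{eq:quadratic}
B_{v,w}^2+w^2B_{v,w}=2w^2I.
\end{equation}
We note that $w^2<\delta_w\le\sqrt3\,w^2$, that $\beta_2/\delta_2>1/6$, and that $\beta_w\to2$ as $w\to\infty$.

\subsection{Reduction to a pair interaction}
Define quadratic polynomials $\mathcal I_{ww'}$ by $\mathcal I_{ww'}(0)=0$ and
\begin{equation}\label{eq:interaction}
\mathcal I_{ww'}'(s)=\tfrac32w^2w'^2+\tfrac14\delta_w\delta_{w'}(1-2s)=\mathcal I'_{ww'}(0)(1-\kappa_{ww'}s).
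\end{equation}
The bounds on $\delta_w$ give $2/7\le\kappa_{ww'}\le2/3$. For integers $w_j\ge2$ and masses $b_j>0$, consider the function
\[
\mathcal E=\sum_{1\le j<k\le\ell}b_jb_k\,\mathcal I_{w_jw_k}\big(|v_j^*v_k|^2\big)\qquad\text{on }(\CP^{m-1})^\ell.
\]
A critical point is called nondegenerate if the kernel of the Hessian is the tangent space of its $U(m)$-orbit.

\begin{lemma}\label{lem:reduction}
If $(v_j)$ is a nondegenerate critical point of $\mathcal E$, then $(I,B_{v_1,w_1},\dots,B_{v_\ell,w_\ell})$ is a limit of balanced systems.
\end{lemma}
\begin{proof}
Write $\beta_j,\delta_j$ for $\beta_{w_j},\delta_{w_j}$, and let $a_j=b_j/\delta_j$ and $\mu_j=\varepsilon a_j$ for $j\ge1$. Let $P_j$ be a variable orthogonal projection of rank one, and put $A_j=\beta_jI-\delta_jP_j$. We substitute
\[
B_0=I+\varepsilon X_0,\qquad B_j=A_j+\varepsilon X_j,\qquad\Xi=\varepsilon\Xi',
\]
where $X_0$ is Hermitian and $X_j$ is Hermitian and commutes with $P_j$. By \eqref{eq:quadratic}, $F$ vanishes at $\varepsilon=0$. Thus $G=F/\varepsilon$ is a smooth function of $(\varepsilon,P,X,\Xi')$. At $\varepsilon=0$, with sums over $k\ge1$,
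\begin{align*}
G_0&=4X_0+\sum a_k(A_k^2-w_k^2A_k+4w_k^2I),\\
G_j&=\{A_j,X_j\}+w_j^2X_j+\{A_j,X_0\}-w_j^2X_0+[\Xi',A_j]\\
&\quad+\sum a_k\big(\tfrac14\{A_k,\{A_k,A_j\}\}-w_j^2w_k^2A_k\big)+(\text{a polynomial in }A_j).
\end{align*}
The equation $G_0=0$ gives $X_0=\frac12\sum a_kw_k^2(A_k-3I)$.

Decompose $G_j$ into blocks with respect to $P_j$. The operator $\{A_j,\cdot\}+w_j^2$ equals $\pm\delta_j$ on the diagonal blocks and zero on the off-diagonal part. Hence the diagonal blocks of $G_j=0$ determine $X_j$, and the off-diagonal part is
\[
G_j^{\od}=\sum a_k\big(\tfrac14\{A_k^2,A_j\}+\tfrac12A_kA_jA_k-2w_j^2w_k^2A_k\big)^{\od}-\delta_j[\Xi',P_j].
\]
Define $s_{jk}$ by $P_kP_jP_k=s_{jk}P_k$. Then $A_k^{\od}=-\delta_kP_k^{\od}$, and
\[
\{A_k^2,A_j\}^{\od}=-w_j^2w_k^2\delta_kP_k^{\od},\qquad
(A_kA_jA_k)^{\od}=\big(\beta_kw_j^2+\delta_k\beta_j-\delta_j\delta_ks_{jk}\big)\delta_kP_k^{\od}.
\]
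Moreover, $\beta_kw_j^2+\delta_k\beta_j=\frac12(\delta_j\delta_k-w_j^2w_k^2)$. For the metric given by the complex trace, $P_k^{\od}$ is the gradient of $s_{jk}$ with respect to $P_j$. Therefore
\[
b_jG_j^{\od}=\sum_kb_jb_k\mathcal I'_{w_jw_k}(s_{jk})P_k^{\od}-b_j\delta_j[\Xi',P_j]
=\nabla_j\mathcal E-b_j\delta_j[\Xi',P_j].
\]

This vanishes at $P_j=v_jv_j^*$, $\Xi'=0$. Let $O$ be the tangent space of the orbit there. Variations of $P$ produce $O^\perp$. Variations of $\Xi'$ produce the image of $O$ under the positive definite map $\operatorname{diag}(b_j\delta_j)$, which is a complement of $O^\perp$. Thus $G$ has a zero with surjective differential at $\varepsilon=0$, and hence one nearby for small $\varepsilon>0$. By the chain rule, $dF$ is surjective at the corresponding zero of $F$.
\end{proof}

\subsection{A supply of equilibria}
Let $e_1,\dots,e_m$ be the standard basis. For $S\subset\{1,\dots,m\}$ put $\one_S=\sum_{a\in S}e_a$, and let $\one=\sum_ae_a$ and $\omega=e^{2\pi i/3}$. We call a unit vector \emph{special} if it is a multiple of
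\[
\one_S\ \text{ with }\ 1\le|S|\le3\ \text{ or }\ |S|\ge m/3,\qquad\text{or of}\qquad e_a+\omega e_b+\omega^2e_c
\]
with $a,b,c$ distinct. Using three scales of masses, we can place points near any collection of special vectors.

\begin{lemma}\label{lem:equilibria}
Let $m\ge36$ and $\ell\ge m+1$. Let $v_a=e_a$ for $a\le m$, let $v_{m+1}=\one/\sqrt m$, and let $w_1=\dots=w_{m+1}=2$. For $j>m+1$, let $v_j$ be any special vector and $w_j\ge2$ any integer. Then $(I,B_{v_1,w_1},\dots,B_{v_\ell,w_\ell})$ is a limit of balanced systems.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:reduction}, it suffices to find nondegenerate critical points arbitrarily close to $(v_j)$. We take $b_1=\dots=b_m=1$, $b_{m+1}=\eta$, and $b_j=\eta'$ for $j>m+1$, where $\eta'\ll\eta\ll1$.

First consider only the first $m+1$ points. With $u=v_{m+1}$, $\mathcal I=\mathcal I_{22}$ and $\kappa=\kappa_{22}$, their energy is
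\[
\mathcal E_\eta=\sum_{a<b}\mathcal I(|v_a^*v_b|^2)+\eta\sum_a\mathcal I(|v_a^*u|^2).
\]
The first sum has a Morse--Bott minimum along the manifold where $v_1,\dots,v_m$ are orthogonal. On this manifold the second sum is $\mathcal I'(0)(1-\frac\kappa2\sum|v_a^*u|^4)$. It has a Morse--Bott maximum where all $|v_a^*u|^2=1/m$, and this set is a single free orbit of $PU(m)$. Work on a slice, and divide the critical point equations tangent to the manifold by $\eta$. The implicit function theorem then gives a unique nearby critical orbit, which is nondegenerate for small $\eta>0$.

To locate it, consider the curve $u=\one/\sqrt m$, $[v_a]=[e_a+t\one]$, with $t$ real. It is locally the fixed set of complex conjugation and of the simultaneous permutations of coordinates and labels. A critical point along the curve is therefore a critical point. Along the curve,
\[
\mathcal E_\eta=\eta m\,\mathcal I(1/m)+2m(m-1)\mathcal I'(0)t^2+2(m-1)\mathcal I'(1/m)\eta t+O(|t|^3+\eta t^2),
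\]
so the critical point is at
\begin{equation}\label{eq:t}
t=-\frac{1-\kappa/m}{2m}\,\eta+O(\eta^2).
\end{equation}

Next fix $w\ge2$, and put $\tilde{\mathcal I}=\mathcal I_{2w}$ and $\tilde\kappa=\kappa_{2w}$. These $m+1$ points act on a further point $v$ of weight $w$ through the potential
\[
\Psi(v)=\sum_a\tilde{\mathcal I}(|v_a^*v|^2)+\eta\,\tilde{\mathcal I}(|u^*v|^2)=\Psi_0+\eta\Psi_1+O(\eta^2).
\]
Here $\Psi_0=\tilde{\mathcal I}'(0)(1-\frac{\tilde\kappa}2\sum|e_a^*v|^4)$. For each nonempty $S$, it has the Morse--Bott critical torus
\[
T_S=\{[v]:|e_a^*v|^2=1/|S|\text{ for }a\in S\}.
\]
By \eqref{eq:t}, the restriction of $\Psi_1$ to $T_S$ is the following function of $s=|u^*v|^2$:
\[
\Psi_1=\tilde{\mathcal I}(s)-\Big(1-\frac\kappa m\Big)\tilde{\mathcal I}'\Big(\frac1{|S|}\Big)\Big(s-\frac1m\Big).
\]
Consequently,
\[
\frac1{\tilde{\mathcal I}'(0)}\frac{d\Psi_1}{ds}=\tilde\kappa\Big(\frac1{|S|}-s\Big)+\frac\kappa m\Big(1-\frac{\tilde\kappa}{|S|}\Big).
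\]
A special vector with support $S$ is a nondegenerate critical point of $s$ on $T_S$: it is the maximum $s=|S|/m$ for the first type, and a zero for the second. In both cases $|s-1/|S||\ge1/4$, since $m\ge36$. The last expression thus has absolute value at least $1/14-1/36>0$. Every special vector is therefore a nondegenerate critical point of $\Psi_1|_{T_S}$. As before, $\Psi$ has a nearby critical point with invertible Hessian when $\eta$ is small.

Finally, fix $\eta$, restrict the first $m+1$ points to the slice, and divide the equations $\nabla_j\mathcal E=0$ for $j>m+1$ by $\eta'$. At $\eta'=0$ we have just solved this system. Its differential is block triangular with invertible diagonal blocks, so the solution persists and is nondegenerate for small $\eta'>0$.
\end{proof}

\subsection{Cutting out a finite complex}
We first realize $X$ by removing balls from a projective space, with no regard to balancing.

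\begin{lemma}\label{lem:balls}
Let $X$ be a nonempty finite simplicial complex. There are finitely many linear forms $\lambda_i$ on some $\C^d$ such that the Hermitian forms $|x|^2-|\lambda_i(x)|^2$ are transverse and the set $\Omega\subset\CP^{d-1}$ they define is homotopy equivalent to $X$.
\end{lemma}
\begin{proof}
Embed $X$ in an affine chart of some $\CP^{d-1}$ and take a regular neighborhood with smooth boundary. Let $\varrho$ be the signed Fubini--Study distance from its boundary, negative inside. Choose a small $a>0$ such that $\varrho$ is smooth where $|\varrho|\le4a$. Take a finite $\varepsilon$-dense subset $\{[c_i]\}$ of $\{\varrho\ge a\}$, with $|c_i|=1$, and radii $r_i\in(2a-\varepsilon,2a)$. Put $\lambda_i(x)=c_i^*x/\cos r_i$. Then $\Omega$ is the complement of the open balls with these centers and radii, and
\[
\{\varrho\le-a\}\subset\Omega\subset\{\varrho\le-a+2\varepsilon\}.
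\]
Suppose that a point of $\Omega$ lies on the boundary of the $i$th ball. Along the geodesic to $[c_i]$, which has length less than $2a$, the function $\varrho$ increases by at least $2a-2\varepsilon$. By compactness, its initial direction is close to $\nabla\varrho$ when $\varepsilon$ is small. Hence the flow of $-\nabla\varrho$ preserves $\Omega$ and retracts it onto $\{\varrho\le-a\}\simeq X$.

On the unit sphere of $\R\times\C^d$ we have $t^2+|x|^2-|\lambda_i(x)|^2=1-|c_i^*x|^2/\cos^2r_i$. Sard's theorem, applied to each subfamily of the functions $|c_i^*x|^2$, gives transversality for almost all radii.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:algebra}]
Take $\lambda_i(x)=\sum_a\lambda_{ia}x_a$ from Lemma~\ref{lem:balls}. Let $m=3dq$, with $q\ge12$ to be chosen. Index the coordinates of $\C^m$ by $(a,k,r)$, where $1\le a\le d$, $0\le k\le2$ and $1\le r\le q$. Define an isometric embedding
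\[
\iota:\C^d\to\C^m,\qquad(\iota x)_{a,k,r}=\omega^kx_a/\sqrt{3q},
\]
and let $\mathcal V$ be its image. We form a system as in Lemma~\ref{lem:equilibria} from three groups of matrices.

The first group consists of $I$, the matrices $B_{e,2}$ for all standard basis vectors $e$, and $B_{\one/\sqrt m,2}$. To adjust the parity of $\ell$, we may repeat one $B_{e,2}$. All these forms are positive definite on $\mathcal V$, since $\one\perp\mathcal V$ and $1/(3q)<\beta_2/\delta_2$.

For the second group, fix $w$ so large that $\gamma=(2d\beta_w/\delta_w)^{1/2}$ satisfies $\gamma|\lambda_{ia}|<1/2$ for all $i,a$. Let $S_i$ contain, for each $a$ and $k$, exactly
\[
\big\lfloor q\big(\tfrac12+\gamma\operatorname{Re}(\lambda_{ia}\omega^{-k})\big)\big\rfloor
\]
of the indices $(a,k,r)$. As $q\to\infty$ we have $|S_i|=m/2+O(1)$, so $v_i=\one_{S_i}/\sqrt{|S_i|}$ is special. The identity $\sum_k\operatorname{Re}(\lambda\omega^{-k})\omega^k=\frac32\lambda$ gives $v_i^*\iota x\to\gamma\lambda_i(x)/\sqrt{2d}$. Hence
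\[
B_{v_i,w}(\iota x)\longrightarrow\beta_w\big(|x|^2-|\lambda_i(x)|^2\big).
\]
By Lemma~\ref{lem:stable}, we can fix $q$ so that the restrictions of the $B_{v_i,w}$ to $\mathcal V$ are transverse and define a set $\Omega_{\mathcal V}\simeq X$.

The third group confines $\Omega$ to a thin neighborhood of $\mathbb P(\mathcal V)$. The space $\mathcal V$ is defined by the equations
\[
z_{a,0,r}+z_{a,1,r'}+z_{a,2,r''}=0,\qquad z_{a,0,1}+\omega z_{a,1,1}+\omega^2z_{a,2,1}=0.
\]
Thus $\mathcal V^\perp$ has a basis of special vectors $v'_j$. We take the matrices $B_{v'_j,w'}$ with $w'$ large.

Use the linear coordinates $x=\iota^*z$ and $y_j=\delta_{w'}^{1/2}(v'_j)^*z$. As $w'\to\infty$, the forms of the first two groups converge to their values at $\iota x$, and those of the third converge to $2|x|^2-|y_j|^2$. The limit system is transverse. Indeed, at a nonzero point satisfying its inequalities we have $|y_j|^2\le t^2+2|x|^2$, so $(t,x)\ne0$. If equality holds for some $j$, then $y_j\ne0$, and $y_j$ occurs in no other form. The set defined by the limit system is a polydisc bundle over $\Omega_{\mathcal V}$.

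By Lemma~\ref{lem:stable}, for large $w'$ our system is transverse and defines a set homotopy equivalent to $X$. The same holds for all nearby systems, and Lemma~\ref{lem:equilibria} provides a balanced one with $B_0>0$.
\end{proof}

\section{The approximate solitons}\label{sec:approx}
From now on, $B^\circ$ is a system as in Theorem~\ref{thm:existence}, balanced with data $w,\mu^\circ,\Xi^\circ$. For each large $n\equiv\ell\pmod2$, choose odd integers $p_0,\dots,p_\ell$ such that
\[
n=2m-1+\sum_jp_j,\qquad p:=p_0,\qquad\mu_j:=p_j/p\to\mu_j^\circ\quad\text{as }n\to\infty.
\]
The construction depends on a parameter $\mathbf b=(B,\Xi,\Theta)$, with $\Theta$ Hermitian, in a small fixed closed ball about $(B^\circ,\Xi^\circ,0)$. \emph{Unless stated otherwise, all constants are independent of $n$ and $\mathbf b$, and $n$ is large.}

\subsection{The manifold and its ends}
For $z\in\C^m$, put
\begin{gather*}
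Q_j=\mu_jB_j,\qquad\tau_j=2\big(p_j-1-\tr Q_j+2\mu_jw_j^2/\varkappa\big),\qquad U_j=\tau_j+Q_j(z),\\
s=|z|^2,\qquad\rho^2=p+s.
\end{gather*}
Write $Z=(z,y_0,\dots,y_\ell)$ with $y_j\in\C^{(p_j+1)/2}$, and define
\[
\Sigma=\{Z:|y_j|^2=U_j\text{ for all }j\}.
\]
The image of $\Sigma$ in $\C^m$ is the star-shaped set $\mathcal D=\{U_j\ge0\text{ for all }j\}$.

Let $J$ be multiplication by $i$, and let $\pi_j$ be the projection onto the $y_j$-factor. Extending matrices on $\C^m$ by zero, set
\[
S_j=\pi_j-Q_j,\qquad N_j=S_jZ,\qquad K=J|_{\C^m}+\sum_jw_jJ\pi_j,\qquad\xi=KZ.
\]
The $N_j$ are the normals of the quadrics. Their Gram matrix $\Gamma_{ij}=\delta_{ij}U_j+\langle Q_iz,Q_jz\rangle$ satisfies
\[
\sum c_ic_j\Gamma_{ij}=\sum c_j^2U_j+\Big|\sum c_jQ_jz\Big|^2.
\]
We have $\tau_j=2p\mu_j+O(1)$. Transversality with $t^2=2p$, homogeneity and compactness therefore give
\begin{equation}\label{eq:Gram}
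C^{-1}\rho^2\le(\Gamma_{ij})\le C\rho^2\qquad\text{on }\mathcal D.
\end{equation}
Thus $\Sigma$ is a smooth, properly embedded submanifold.

The field $\xi$ generates an isometric circle action on $\Sigma$. Since $B_0>0$, we have $|y_0|^2\ge\tau_0$. As $w_0=1$, the action is free, and $|\xi|$ is comparable to $\rho$. We define
\[
M=\Sigma/U(1),\qquad f=|Z|^2/4,
\]
and give $M$ the quotient metric $g$. It is complete, of dimension $n$, and $s$ is proper on it. The group $\mathcal G=\prod_jU((p_j+1)/2)$ acts on $M$ and preserves $g$ and $f$.

\begin{lemma}\label{lem:topology}
The manifold $M$ is connected and simply connected. Outside a compact set it is diffeomorphic to $Y_B\times(0,\infty)$, where $Y_B$ is a closed manifold with an $r$-connected map to $\Omega(B^\circ)$, and $r=\min_jp_j$.
\end{lemma}
\begin{proof}
Dividing $Z$ by $|z|=1/t$ turns the equations into $|z|=1$, $|y_j|^2=\tau_jt^2+Q_j(z)$. By transversality, $t$ is a proper submersion on this set near $t=0$. Ehresmann's theorem gives the product structure, with
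\[
Y_B=\{|z|=1,\ |y_j|^2=Q_j(z)\}/U(1).
\]
Again by transversality, $\{y_j=0\}$ is a submanifold of codimension $p_j+1$. The inclusion of the complement of these submanifolds into $Y_B$ is therefore $r$-connected. This complement is a bundle over the interior of $\Omega(B)$ with fiber $\prod S^{p_j}$. Hence $Y_B\to\Omega(B)\cong\Omega(B^\circ)$ is $r$-connected.

In the same way, $\Sigma$ is $\{U_j>0\text{ for all }j\}\times\prod S^{p_j}$ away from submanifolds of codimension greater than $r$. Thus $\Sigma$, and with it $M$, is connected and simply connected.
\end{proof}

\subsection{Curvature estimates}
We regard tensors on $M$ as circle-invariant sections of the tensor powers of the horizontal bundle $\mathcal H=T\Sigma\cap\xi^\perp$. The orthogonal projection onto $\mathcal H$ is
\[
\Pi=I-\sum\Gamma^{ij}N_i\otimes N_j-|\xi|^{-2}\xi\otimes\xi.
\]
The connection $\nabla$ is the Euclidean derivative $D$ followed by $\Pi$ in every index. Put $\hat S_j=\Pi S_j\Pi$ and $\hat K=\Pi K\Pi$. For a Euclidean vector field $A$,
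\begin{equation}\label{eq:nabla}
\nabla(\Pi A)=\Pi(DA)\Pi-\sum\Gamma^{ij}\langle A,N_i\rangle\hat S_j-|\xi|^{-2}\langle A,\xi\rangle\hat K.
\end{equation}
By the Gauss and O'Neill formulas, the sectional curvature of $M$ on orthonormal vectors $v,v'$ is
\[
\sum\Gamma^{ij}\big(\langle S_iv,v\rangle\langle S_jv',v'\rangle-\langle S_iv,v'\rangle\langle S_jv,v'\rangle\big)+3|\xi|^{-2}\langle Kv,v'\rangle^2.
\]
Hence $\Rm$ is a combination of $\Gamma^{ij}\hat S_i\otimes\hat S_j$ and $|\xi|^{-2}\hat K\otimes\hat K$ with permuted indices, and
\begin{equation}\label{eq:Rm}
\Rm(h)=\sum\Gamma^{ij}\big(\langle\hat S_i,h\rangle\hat S_j-\hat S_ih\hat S_j\big)-3|\xi|^{-2}\hat Kh\hat K.
\end{equation}
Apply \eqref{eq:nabla} to $A=Z/2$, using $\langle Z,N_i\rangle=\tau_i$, and \eqref{eq:Rm} to $h=g$. This gives
\begin{equation}\label{eq:E}
E=\sum\Gamma^{ij}\big(t_i\hat S_j-\hat S_i\hat S_j\big)-3|\xi|^{-2}\hat K^2,
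\end{equation}
where $t_j=\tr\hat S_j-\tau_j/2$. By the choice of $\tau_j$,
\begin{equation}\label{eq:tj}
t_j=2-\frac{2\mu_jw_j^2}{\varkappa}-\Gamma^{jj}U_j+\sum_{k,l}\Gamma^{kl}\langle Q_jQ_kz,Q_lz\rangle-\frac{w_j^2U_j-Q_j(z)}{|\xi|^2}.
\end{equation}

To estimate these expressions, call a function $a(z)$ a \emph{symbol} if $|\partial^ka|\le C_k\rho^{-k}$ on $\mathcal D$ for all $k\ge0$. By \eqref{eq:Gram}, the functions $z/\rho$, $U_j/\rho^2$, $\rho^2\Gamma^{ij}$, $\rho^2|\xi|^{-2}$ and $t_j$ are symbols. Let $\mathbf e_A$ run through the $2m$ real coordinate vectors of $\C^m$ and the fields $y_j/\rho$, $Jy_j/\rho$. Let $\mathfrak A$ be the set of fields
\begin{equation}\label{eq:class}
T=\sum_j(a_j+b_jJ)\pi_j+\sum_{A,A'}c_{AA'}\,\mathbf e_A\otimes\mathbf e_{A'}
\end{equation}
whose coefficients are symbols. Along $\Sigma$, this set is closed under products and transposes, and it contains $S_j$, $K$ and $\Pi$.

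We have $|D^k\mathbf e_A|\le C_k$ for $k\ge0$, and hence $|D^k\Pi|\le C_k$ for $k\ge1$. Thus the restriction of a Euclidean tensor $T$ to $\mathcal H$ satisfies $|\nabla^kT|\le C_k\sum_{i\le k}|D^iT|$. In particular, for \eqref{eq:class} with arbitrary smooth coefficients,
\begin{equation}\label{eq:calculus}
|\nabla^kT|\le C_k\sum_{i\le k}\big(\sqrt p\,|\partial^ia|+\sqrt p\,|\partial^ib|+|\partial^ic|\big).
\end{equation}

\begin{lemma}\label{lem:geometry}
We have $\rho^2E\in\mathfrak A$ and
\begin{gather}
|\nabla^k\Rm|\le C_kp\rho^{-2},\qquad|\nabla^kE|\le C_k\sqrt p\,\rho^{-2},\label{eq:bounds}\\
\Delta_fs=-s+O(1),\qquad|\nabla s|^2\le4s.\label{eq:s}
\end{gather}
Moreover, $2\langle\Rm(h),h\rangle\le\nu|h|^2$ for all symmetric $h$, where
\begin{equation}\label{eq:nu}
\nu=\min\{1+C(1+s)/p,\ Cp\rho^{-2}\}.
\end{equation}
\end{lemma}
\begin{proof}
The first assertions follow from the curvature formulas and \eqref{eq:calculus}. Applying \eqref{eq:nabla} to $\nabla s=2\Pi(z,0)$ gives
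\[
\Delta_fs=-s+2\sum_{a=1}^{2m}|\Pi\mathbf e_a|^2+2\sum\Gamma^{ij}Q_i(z)t_j,
\]
where the $\mathbf e_a$ are the coordinate vectors of $\C^m$. This proves \eqref{eq:s}. By \eqref{eq:Rm},
\begin{equation}\label{eq:Rmform}
\langle\Rm(h),h\rangle=\sum\Gamma^{ij}\langle S_i,h\rangle\langle S_j,h\rangle+O(\rho^{-2})|h|^2.
\end{equation}
Now use \eqref{eq:Gram}, together with $\langle S_i,S_j\rangle=p_j\delta_{ij}+O(1)$ and $\Gamma_{ij}=2p_j\delta_{ij}+O(1+s)$.
\end{proof}

\subsection{The error near the center}
We need a better approximation where $z$ is bounded. At a point where all $y_j\ne0$, let $\mathcal B_j\subset\mathcal H$ be the complex orthogonal complement of $y_j$ in its factor. At such points the coefficients in \eqref{eq:class} are unique. If $T$ is a symmetric tensor on $M$, then $b_j=0$, and $a_j=a_j(T)$ is its eigenvalue on $\mathcal B_j$. By circle invariance, $a_j$ is an even function of $z$.

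Let $o_1,\dots,o_\ell$ be an orthonormal basis of the orthogonal complement of $(w_j\sqrt{\tau_j})_j$ in $\R^{\ell+1}$, chosen continuously in $\mathbf b$, and put
\[
\theta_\alpha=\Pi\sum_jo_{\alpha j}\tau_j^{-1/2}Jy_j.
\]
These are Killing fields on $M$ that preserve $f$. Along $\{z=0\}$ they are orthonormal, and
\[
\mathcal H=\bigoplus_j\mathcal B_j\oplus\C^m\oplus\operatorname{span}\{\theta_\alpha\}.
\]
By \eqref{eq:E}, $E$ preserves this splitting. Let $\gamma_{\alpha\beta}=O(1/p)$ be the value of $E(\theta_\alpha,\theta_\beta)$ at $z=0$.

Fix a smooth $\chi\ge0$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Define
\begin{gather*}
t_j^0=1-\frac{3\mu_jw_j^2}{\varkappa},\qquad
\Lambda_0=\sum_k\big(t_k^0B_k+\mu_kB_k^2\big)-\frac3\varkappa I,\qquad
\Lambda=\frac{\Lambda_0-4\Xi+p^{-1/2}\Theta}{2p},\\
V=\chi(s/p)\,\Pi(\Lambda z,0),\qquad h_1=-2\chi(s/p)\sum\gamma_{\alpha\beta}\,\theta_\alpha\otimes\theta_\beta,\qquad
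\tilde E=E+\tfrac12\mathcal L_Vg-\tfrac12Lh_1.
\end{gather*}
We measure errors with the weights
\begin{equation}\label{eq:weights}
\phi=\Big(\frac{1+s}{1+s/p}\Big)^{5/4},\qquad\sigma=(1+s/p)^{-1/4}.
\end{equation}
They satisfy $1\le\phi\le p^{5/4}$ and $p\rho^{-2}\le\sigma\le1$. The next proposition shows how the map $F$ arises.

\begin{proposition}\label{prop:error}
We have $\rho^2\tilde E\in\mathfrak A$. At $z=0$,
\begin{equation}\label{eq:center}
\tilde E=\tfrac12p^{-3/2}\Theta+O(p^{-2})
\end{equation}
in operator norm. There are bounded constants $c_j$ such that, for $s\le p$,
\begin{equation}\label{eq:bulk}
p^2a_j(\tilde E)=c_j+\tfrac12z^*F_j(B,\Xi)z+O\big(p^{-1/2}(1+s)^2\big).
\end{equation}
Moreover, for $k\le3$,
\begin{equation}\label{eq:errorbounds}
\begin{gathered}
|\nabla^k\tilde E|\le Cp^{-3/2}\phi\sigma,\qquad|\nabla^kh_1|\le Cp^{-1}\sigma,\\
|\nabla^kE|+|\nabla^kV|\le C\min\{p^{-1/2}\sigma,\ p^{-1}\phi\}.
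\end{gathered}
\end{equation}
\end{proposition}
\begin{proof}
Put $\zeta=z/\sqrt{2p}$. In the following expansions, a Hermitian matrix stands for its quadratic form at $\zeta$, and $\approx$ means that the Taylor coefficients in $\zeta$ of order at most two agree up to $O(1/p)$. From the definitions,
\[
2p\,\Gamma^{ij}\approx\frac{\delta_{ij}}{\mu_j}(1-B_j)-\frac12\{B_i,B_j\},\qquad
\frac{U_j}{2p}\approx\mu_j(1+B_j),\qquad\frac{|\xi|^2}{2p}\approx\varkappa+H.
\]
Substitution in \eqref{eq:tj} gives
\[
t_j\approx t_j^0+\mu_j\Big(B_j^2+\sum_k\mu_kB_kB_jB_k-\frac{w_j^2-1}{\varkappa}B_j+\frac{w_j^2}{\varkappa^2}H\Big).
\]
By \eqref{eq:E}, $a_j(E)=\sum_i\Gamma^{ij}t_i-\Gamma^{jj}+3w_j^2|\xi|^{-2}$. The constant terms cancel, and
\begin{equation}\label{eq:aE}
2p\,a_j(E)\approx2B_j^2+\sum_k\mu_kB_kB_jB_k+\frac{2w_j^2+1}{\varkappa}B_j-\frac{2w_j^2}{\varkappa^2}H-\frac12\sum_kt_k^0\{B_k,B_j\}.
\end{equation}
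Also by \eqref{eq:E}, the $\C^m$-block of $E$ at $z=0$ is $-\Lambda_0/(2p)+O(p^{-2})$.

By \eqref{eq:nabla}, $\rho^2\mathcal L_Vg\in\mathfrak A$, and for $s\le p$,
\[
\tfrac12\mathcal L_Vg=\frac1{2p}\Pi(\Lambda_0+p^{-1/2}\Theta)\Pi+\sum\Gamma^{ij}\langle\Lambda z,Q_iz\rangle\hat S_j.
\]
Hence
\begin{equation}\label{eq:aV}
2p\,a_j(\tfrac12\mathcal L_Vg)\approx\tfrac12\{\Lambda_0+p^{-1/2}\Theta,B_j\}+2[\Xi,B_j].
\end{equation}
The right sides of \eqref{eq:aE} and \eqref{eq:aV} add up to $2F_j(B,\Xi)+\frac12p^{-1/2}\{\Theta,B_j\}$.

A Killing field $\theta$ that preserves $f$ satisfies $\Delta_f\theta=-(\Ric+\nabla^2f)\theta=-\frac12\theta-E\theta$. By \eqref{eq:nabla}, $\sqrt p\,\nabla\theta_\alpha\in\mathfrak A$ on $\{s\le2p\}$. Together with \eqref{eq:Rm}, this shows that $p^2(Lh_1+h_1)\in\mathfrak A$ on $\{s\le p\}$. Using \eqref{eq:s} for the cutoff, we also get $\rho^2Lh_1\in\mathfrak A$ everywhere. Now $a_j(h_1)=0$, and $\frac12h_1$ cancels the $\theta$-block of $E$ at $z=0$. This proves the first assertion, \eqref{eq:center} and, by Taylor's formula for even symbols, \eqref{eq:bulk}.

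At $z=0$ the coefficients of $\tilde E$ satisfy $a_j=O(p^{-2})$, $\partial a_j=0$ and $c_{AA'}=O(p^{-3/2})$. Their $k$th derivatives are $O(p^{-1-k/2})$. Taylor's formula on $\mathcal D$ and \eqref{eq:calculus} give $|\nabla^k\tilde E|\le Cp^{-3/2}(1+s)$. Similarly,
\[
|\nabla^kE|\le Cp^{-1}+Cp^{-3/2}s,\qquad|\nabla^kV|\le C(1+|z|)/p,\qquad|\nabla^kh_1|\le C/p.
\]
These bounds imply \eqref{eq:errorbounds} for $s\le2p$. For $s\ge2p$, the corrections vanish and we use \eqref{eq:bounds}.
\end{proof}

\section{Linear estimates independent of the dimension}\label{sec:linear}

\subsection{A Schauder estimate}
For a positive weight $W$ and an integer $j\ge0$, define
\begin{align*}
\|T\|_{j,W}&=\sum_{i\le j}\big\|W^{-1}|\nabla^iT|\big\|_{L^\infty},\\
\|T\|_{j+1/2,W}&=\sup_{0<r\le1}r^{-1/2}\inf_{T=T'+T''}\big(\|T'\|_{j,W}+r\|T''\|_{j+1,W}\big),
\end{align*}
with weak derivatives. Then $\|T\|_{j,W}\le\|T\|_{j+1/2,W}\le\|T\|_{j+1,W}$. For fixed $n$, the middle norm controls the local $C^{j,1/2}$ norms. The decomposition $S*T=(S'*T+S''*T')+S''*T''$ gives
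\begin{equation}\label{eq:product}
\|S*T\|_{1/2,WW'}\le C\|S\|_{1/2,W}\|T\|_{1/2,W'}.
\end{equation}

For fixed $n$, the manifold $M$ has bounded geometry, and $\nabla^2f$ is bounded together with its derivatives. Pulling back by the flow of $\nabla f$ removes the drift from $\partial_th=Lh$. Standard parabolic theory therefore gives a semigroup $e^{tL}$ on bounded tensors, which preserves boundedness of derivatives. Since $s$ is proper and $\Delta_fs\le C$, the maximum principle holds for bounded subsolutions, and bounded solutions are unique. We now make the estimates uniform in $n$.

\begin{lemma}\label{lem:schauder}
Let $W=\phi$ or $W=\phi\sigma$. For $0\le i\le j\le3$ and $0<t\le1$,
\begin{equation}\label{eq:smoothing}
\|e^{tL}\psi\|_{j,W}\le Ct^{-(j-i)/2}\|\psi\|_{i,W}.
\end{equation}
The operator $\mathcal R\psi=-\int_0^1e^{tL}\psi\,dt$ satisfies
\begin{equation}\label{eq:parametrix}
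L\mathcal R\psi=\psi-e^L\psi,\qquad\|\mathcal R\psi\|_{5/2,W}\le C\|\psi\|_{1/2,W}.
\end{equation}
\end{lemma}
\begin{proof}
For \eqref{eq:smoothing} we may assume, by mollification, that $\psi$ is smooth with bounded derivatives. Let $h=e^{tL}\psi$. By \eqref{eq:commute} and \eqref{eq:bounds},
\[
(\partial_t-\Delta_f)|\nabla^kh|^2\le-2|\nabla^{k+1}h|^2+C\sum_{l\le k}|\nabla^lh|^2.
\]
Thus $G=\sum_{k\le j}(t/2)^{\max\{k-i,0\}}|\nabla^kh|^2$ satisfies $(\partial_t-\Delta_f)G\le CG$. By \eqref{eq:s}, $\Delta_fW^2\le CW^2$. Comparing $G$ with $e^{Ct}W^2\|\psi\|_{i,W}^2$ proves \eqref{eq:smoothing}.

Decomposing $\psi$ at the scale $r=\sqrt t$ now gives $\|e^{tL}\psi\|_{j,W}\le Ct^{1/4-j/2}\|\psi\|_{1/2,W}$ for $j=2,3$. Split the integral defining $\mathcal R\psi$ at $t=r^2$. The first part has $\|\cdot\|_{2,W}$-norm at most $Cr^{1/2}\|\psi\|_{1/2,W}$, and the second has $\|\cdot\|_{3,W}$-norm at most $Cr^{-1/2}\|\psi\|_{1/2,W}$. This proves \eqref{eq:parametrix}.
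\end{proof}

\subsection{The limit operator}
From now on, all two-tensors are symmetric and $\mathcal G$-invariant. Let $\hat g_j$ be the orthogonal projection onto $\mathcal B_j$, divided by $\sqrt{p_j-1}$. Let $\vartheta_A$ run through the $2m$ fields $\Pi\mathbf e_a$ and the $\ell$ fields $\theta_\alpha$. Where $s$ is bounded and $n$ is large, the $\vartheta_A$ form a basis of the orthogonal complement of $\bigoplus\mathcal B_j$ in $\mathcal H$. Invariance under the isotropy group $\prod U(\mathcal B_j)$ gives a unique expression
\[
h=\sum_ju_j(z)\hat g_j+\sum_{A,A'}k_{AA'}(z)\,\vartheta_A\otimes\vartheta_{A'}.
\]
We write $[h]=(u,k)$. This is a circle-equivariant function of $z$ with values in the fixed space $\R^{\ell+1}\oplus\operatorname{Sym}^2_{\R}(\C^m\oplus\R^\ell)$.

Let $d\gamma=e^{-s/4}dz$ and $\Delta_\gamma=\Delta-\frac12z\cdot\partial$ on $\C^m$. Let $P$ be the projection of $\C^m\oplus\R^\ell$ onto $\R^\ell$, and define
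\[
L_\infty(u,k)=\big(\Delta_\gamma u+u,\ \Delta_\gamma k-\tfrac12\{P,k\}\big).
\]
This operator is essentially self-adjoint on $L^2(\gamma)$. The Hermite polynomials of degree $d$ have eigenvalue $-d/2$ for $\Delta_\gamma$. Hence the equivariant kernel $\mathcal K$ of $L_\infty$ consists of the pairs
\[
u_j=C_j(z)-2\tr C_j,\qquad k=C',
\]
where $C_0,\dots,C_\ell,C'$ are constant Hermitian $m\times m$ matrices. We identify $\mathcal K$ with the space of such tuples, and denote the $L^2(\gamma)$-projection onto it by $\pr$. Below, $\chi$ means $\chi(s)$. For $e\in\mathcal K$, we also regard $\chi e$ as a tensor on $M$. By \eqref{eq:calculus}, $\|\chi e\|_{3,\phi\sigma}\le C|e|$. The map $e\mapsto\pr(\chi e)$ is positive definite on $\mathcal K$.

\begin{lemma}\label{lem:limit}
Suppose that $Lh=\psi$ on $\{s\le s_n\}$ along a sequence with $n\to\infty$ and $s_n\to\infty$. Assume that $|h|+|\nabla h|$ is bounded and that $[\psi]\to\psi_\infty$, both uniformly for $z$ in compact sets. Then a subsequence of $[h]$ converges locally uniformly to a solution of $L_\infty h_\infty=\psi_\infty$.
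\end{lemma}
\begin{proof}
Let $z$ range over a compact set. The $\vartheta_A$ are orthonormal up to $o(1)$. The projection onto $\mathcal B_j$ is $\pi_j-U_j^{-1}(y_j\otimes y_j+Jy_j\otimes Jy_j)$, whose derivative is bounded. Thus $|\nabla\hat g_j|=o(1)$. By \eqref{eq:nabla},
\[
|\nabla(\Pi\mathbf e_a)|=o(1),\qquad\nabla\theta_\alpha=\sum_jo_{\alpha j}\tau_j^{-1/2}J|_{\mathcal B_j}+o(1),\qquad
\langle\nabla\theta_\alpha,\nabla\theta_\beta\rangle\to\tfrac12\delta_{\alpha\beta}.
\]
Up to these errors, $\nabla h$ is a sum of three orthogonal parts: the derivative falls on the coefficients, on a field $\theta_\alpha$ in the first slot, or on one in the second slot. Using also \eqref{eq:Rmform}, we obtain
\[
|\nabla h|^2=|\partial[h]|^2+|Pk|^2+o(1)\big(|[h]|^2+|\partial[h]|^2\big),\qquad
2\langle\Rm(h),h\rangle=|u|^2+o(1)|[h]|^2.
\]
In particular, the functions $[h]$ are locally uniformly Lipschitz. A subsequence converges locally uniformly, and its first derivatives converge weakly.

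Up to a constant, integration of an invariant function against $e^{-f}dv_g$ is integration over $z$ with density
\[
(1+o(1))\,e^{-s/4}\prod_j\Big(1+\frac{Q_j(z)}{\tau_j}\Big)^{p_j/2}e^{-Q_j(z)/4}\longrightarrow e^{-s/4}.
\]
Polarize the two identities above, and test $Lh=\psi$ against a tensor with fixed, compactly supported, equivariant coefficients. The limit is the weak form of $L_\infty h_\infty=\psi_\infty$.
\end{proof}

\subsection{Inversion modulo the kernel}
We combine this limit with a barrier on the exterior region.

\begin{lemma}\label{lem:apriori}
Let $s_*\ge p$ be a regular value of $s$, or let $s_*=\infty$. Let $h$ be bounded and smooth on $\{s\le s_*\}$ and zero on its boundary. If $Lh=\psi+\chi e$ with $e\in\mathcal K$, then
\[
\|h\|_{0,\phi}+|e|\le C\big(\|\psi\|_{1,\phi\sigma}+|\pr(\chi[h])|\big),
\]
where $C$ is also independent of $s_*$.
\end{lemma}
\begin{proof}
Put $x=s/p$. By \eqref{eq:nu}, $\nu\le\frac98(1+x)^{-1}+C_1x(1+x)^{-2}$. Define
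\[
\Phi=\Big(\frac s{1+x}\Big)^{5/4}\exp\Big(2C_1\int_0^x(1+y)^{-5/4}dy\Big),\qquad
\beta=\frac{s\Phi'}{\Phi}=\frac5{4(1+x)}+\frac{2C_1x}{(1+x)^{5/4}}.
\]
Then $\Phi$ is comparable to $\phi$ for $s\ge1$, while $\beta\ge c\sigma$ and $\nu\le\frac9{10}\beta$. Since $|s^2\Phi''|\le C\beta\Phi$, \eqref{eq:s} gives $\Delta_f\Phi=-(1+O(1/s))\beta\Phi$. The same formula holds for $s\Phi$, with $\beta+1$ in place of $\beta$. Hence, for a fixed $s_0>2$,
\[
(\Delta_f+\nu)\Phi\le-c\phi\sigma,\qquad(\Delta_f+\nu)(s\Phi)\le0\qquad\text{on }\{s\ge s_0\}.
\]
On this set, Kato's inequality gives $(\Delta_f+\nu)|h|\ge-|\psi|$ wherever $h\ne0$. Apply the maximum principle to $(|h|-\varepsilon s\Phi)/\Phi$ and let $\varepsilon\downarrow0$. We obtain
\begin{equation}\label{eq:outer}
\|h\|_{0,\phi}\le C\Big(\sup_{s\le s_0}|h|+\|\psi\|_{0,\phi\sigma}\Big).
\end{equation}

Suppose that the lemma fails. Then, along a sequence with $n\to\infty$, we have $\|h\|_{0,\phi}+|e|=1$, while $\|\psi\|_{1,\phi\sigma}$ and $\pr(\chi[h])$ tend to zero. Let $\eta(s)$ be a fixed cutoff function. By \eqref{eq:commute}, \eqref{eq:bounds} and \eqref{eq:s}, for a large constant $A$,
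\[
\Delta_f\big(\eta^2|\nabla h|^2+A|h|^2\big)\ge|\nabla h|^2-C\qquad\text{on the support of }\eta.
\]
So $|\nabla h|$ is locally bounded. Lemma~\ref{lem:limit} gives a limit with $L_\infty h_\infty=\chi e_\infty$ and $|h_\infty|\le(1+s)^{5/4}$. In particular, $h_\infty\in L^2(\gamma)$. Self-adjointness gives $\pr(\chi e_\infty)=0$, so $e_\infty=0$ and $h_\infty\in\mathcal K$. Since $\pr(\chi h_\infty)=0$, we also have $h_\infty=0$. This contradicts \eqref{eq:outer}.
\end{proof}

Let $\mathcal X$ and $\mathcal Y$ be the Banach spaces of invariant symmetric two-tensors with norms
\[
\|h\|_{\mathcal X}=\|h\|_{1,\phi}+\|\nabla h\|_{3/2,\phi\sigma},\qquad\|\psi\|_{\mathcal Y}=\|\psi\|_{1/2,\phi\sigma}.
\]
An element of $\mathcal X$ need not decay at infinity, but its derivatives do.

\begin{proposition}\label{prop:inverse}
For every $\psi\in\mathcal Y$ there is a unique pair $(h,e)\in\mathcal X\times\mathcal K$ such that
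\[
Lh=\psi+\chi e,\qquad\pr(\chi[h])=0.
\]
It satisfies $\|h\|_{\mathcal X}+|e|\le C\|\psi\|_{\mathcal Y}$.
\end{proposition}
\begin{proof}
Uniqueness follows from Lemma~\ref{lem:apriori} with $s_*=\infty$. For existence, let $\|\psi\|_{\mathcal Y}=1$ and put $h=\mathcal R\psi+h'$. By Lemma~\ref{lem:schauder}, $\|\mathcal R\psi\|_{\mathcal X}+\|e^L\psi\|_{3,\phi\sigma}\le C$, and we must solve
\[
Lh'=\psi':=e^L\psi+\chi e,\qquad\pr(\chi[h'])=-\pr(\chi[\mathcal R\psi]).
\]
On $\{s\le s_*\}$ with Dirichlet conditions, this is a Fredholm problem of index zero for $(h',e)$. It is injective by Lemma~\ref{lem:apriori}, and hence solvable. Letting $s_*\to\infty$ with $n$ fixed gives a smooth solution on $M$ with $\|h'\|_{0,\phi}+|e|\le C$.

Uniqueness of bounded solutions of the heat equation gives $h'=e^Lh'+\mathcal R\psi'$. Since $\|\psi'\|_{3,\phi\sigma}\le C$, \eqref{eq:smoothing} yields $\|h'\|_{3,\phi}\le C$. For $j=1,2,3$, \eqref{eq:commute} and \eqref{eq:bounds} then imply
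\[
(\Delta_f-\tfrac12)|\nabla^jh'|\ge-C\phi\sigma
\]
wherever $\nabla^jh'\ne0$. On $\{s\ge p\}$, the weight $\phi\sigma$ is comparable to $p^{3/2}s^{-1/4}$, and $(\Delta_f-\frac12)s^{-1/4}\le-\frac18s^{-1/4}$. Comparison with $Cp^{3/2}s^{-1/4}+\varepsilon s$ gives $|\nabla^jh'|\le C\phi\sigma$ there. On $\{s\le p\}$ this already holds, because $\sigma\ge1/2$. Thus $\|h'\|_{\mathcal X}\le C$.
\end{proof}

\section{The nonlinear problem and the main theorems}\label{sec:proofs}
We look for a soliton metric $\tilde g=g+h_1+h_2$. By \eqref{eq:deturck}, it suffices to solve
\begin{equation}\label{eq:nonlinear}
Lh_2=2\tilde E+2\mathcal N(h_1+h_2)+\chi e,\qquad\pr(\chi[h_2])=0,
\end{equation}
with $e=0$. We first allow an arbitrary $e\in\mathcal K$.

\begin{lemma}\label{lem:fixed}
There is a constant $C_0$ such that, for large $n$ and every $\mathbf b$, equation \eqref{eq:nonlinear} has a unique solution with $\|h_2\|_{\mathcal X}\le C_0p^{-3/2}$. The element $e=e_n(\mathbf b)$ is $O(p^{-3/2})$ and is continuous in $\mathbf b$.
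\end{lemma}
\begin{proof}
By \eqref{eq:errorbounds}, $\|\tilde E\|_{\mathcal Y}\le Cp^{-3/2}$ and $\|\mathcal N(h_1)\|_{\mathcal Y}\le Cp^{-2}$. Let $\|h_2\|_{\mathcal X}\le C_0p^{-3/2}$. Since $\phi\le p^{5/4}$, the tensor $h=h_1+h_2$ satisfies
\begin{equation}\label{eq:small}
\|h\|_{1,1}+\|\nabla h\|_{3/2,\sigma}\le C(1+C_0)p^{-1/4}.
\end{equation}
Each term of $\mathcal Q$ is at least quadratic in $h$ and contains a factor $\nabla h$, $\nabla^2h$ or $\Rm$, which carries the weight $\sigma$. The linear part of $\mathcal N$ has norm $O(p^{-1/2})$ from $\mathcal X$ to $\mathcal Y$, by \eqref{eq:errorbounds}. Using \eqref{eq:product} and the Neumann series for $\tilde g^{-1}-g^{-1}$, we conclude that on this ball
\[
\|\mathcal N(h_1+h_2)-\mathcal N(h_1+h_2')\|_{\mathcal Y}\le C(1+C_0)p^{-1/4}\|h_2-h_2'\|_{\mathcal X}.
\]
Choose $C_0$ large and then $n$ large. Proposition~\ref{prop:inverse} and the contraction principle give the solution and the bound on $e$. Moreover,
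\begin{equation}\label{eq:Nsmall}
\|\mathcal N(h_1+h_2)\|_{\mathcal Y}\le Cp^{-7/4}.
\end{equation}

For continuity, fix $n$ and let $\mathbf b_i\to\mathbf b$. The manifolds and all the data converge smoothly and equivariantly on compact sets. A subsequence of the solutions converges in $C^2_{\mathrm{loc}}\times\mathcal K$. Our norms are lower semicontinuous under this convergence, so the limit solves \eqref{eq:nonlinear} for $\mathbf b$ and lies in the same closed ball. By uniqueness, $e_n(\mathbf b_i)\to e_n(\mathbf b)$.
\end{proof}

The balancing condition now removes the remaining obstruction.

\begin{lemma}\label{lem:zero}
For all large $n$, there is a parameter $\mathbf b$ with $e_n(\mathbf b)=0$.
\end{lemma}
\begin{proof}
Form $F$ with the limiting numbers $\mu^\circ$, and put
\[
\mathbf F(\mathbf b)=\Big(\big(\textstyle\sqrt{\mu_j^\circ}\,F_j(B,\Xi)\big)_j,\ \Theta\Big)\in\mathcal K.
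\]
We claim that $p^{3/2}\pr(\chi e_n)\to-\mathbf F$ uniformly. Take any sequence with $n\to\infty$ and $\mathbf b_n\to\mathbf b$. By Proposition~\ref{prop:error}, a subsequence of $2p^{3/2}[\tilde E]$ converges locally uniformly to a pair $\psi_\infty=(u,k)$ with
\[
u_j=\textstyle\sqrt{\mu_j^\circ}\,z^*F_j(B,\Xi)z+\text{constant},\qquad k=\Theta+(\text{a linear function of }z).
\]
For $k$ we have used \eqref{eq:center} and the bound $O(p^{-1-i/2})$ for the $i$th derivatives of the coefficients of $\tilde E$. Hence $\pr\psi_\infty=\mathbf F(\mathbf b)$.

By \eqref{eq:Nsmall} and Lemma~\ref{lem:limit}, a further subsequence of $p^{3/2}([h_2],e_n)$ converges to a solution of $L_\infty h_\infty=\psi_\infty+\chi e_\infty$ with $h_\infty$ of polynomial growth. Applying $\pr$ gives $\pr(\chi e_\infty)=-\mathbf F(\mathbf b)$, which proves the claim.

Since $B^\circ$ is balanced, $\mathbf F$ vanishes at $(B^\circ,\Xi^\circ,0)$ and has surjective differential there. Restrict $\mathbf b$ to a small ball about this point in an affine subspace on which the differential is an isomorphism. Then $\mathbf F$ has Brouwer degree $\pm1$ on the ball. For large $n$, so does $\pr(\chi e_n)$. It therefore has a zero, and there $e_n=0$.
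\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Fix a large $n$ and the parameter from Lemma~\ref{lem:zero}. By \eqref{eq:small}, $\tilde g=g+h_1+h_2$ is a complete metric, uniformly equivalent to $g$. By \eqref{eq:deturck} and \eqref{eq:nonlinear},
\[
\Ric(\tilde g)+\tfrac12\mathcal L_{\nabla f+V-\mathcal W}\,\tilde g=\tfrac12\tilde g.
\]
This is a quasilinear elliptic system and $\tilde g\in C^{2,1/2}_{\mathrm{loc}}$, so $\tilde g$ is smooth. The vector field grows at most linearly and is therefore complete.

Since $\sigma\to0$ at infinity, \eqref{eq:bounds} and \eqref{eq:small} show that the curvature of $\tilde g$ tends to zero at infinity. By Theorem~\ref{thm:Naber}, $\tilde g$ is a gradient shrinking Ricci soliton. By Lemma~\ref{lem:topology}, $M$ is simply connected, and it is noncompact because $\Omega(B^\circ)\ne\emptyset$. Theorem~\ref{thm:MW} shows that it is asymptotically conical.

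Its link $Y$ and the manifold $Y_B$ are cross-sections of two product structures near infinity. Each product neighborhood of infinity contains one of the other kind, so $Y$ and $Y_B$ are homotopy equivalent. As $\min_jp_j\ge cn$, Lemma~\ref{lem:topology} gives the required map.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:ends}]
Apply Theorem~\ref{thm:existence} to the systems in Proposition~\ref{prop:algebra}, one for each parity of $\ell$. This proves Theorem~\ref{thm:main}. If $X$ consists of $k$ points, the link has exactly $k$ components, and Theorem~\ref{thm:ends} follows.
\end{proof}

\end{document}
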